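# Equivalence of deterministic pushdown automata is elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that inequivalence of deterministic pushdown automata is decidable in nondeterministic doubly exponential time. We also prove that two inequivalent automata are distinguished by a word of at most triply exponential length. The best previous bounds were towers of exponentials whose height grows with the input.

## 1. Introduction

Winter, Bonsangue and Rutten [1] describe context-free languages and power series through their derivatives. They close by proposing the study of coinductive decision procedures for deterministic pushdown automata (DPDA). The main open question about DPDA equivalence is its complexity. We use derivatives of power series to give the first elementary upper bound.

**Previous results.** The problem was posed by Ginsburg and Greibach [2] and proved decidable by Sénizergues [3]. Stirling [4] gave a primitive recursive algorithm, and Jančar [6] made the bound explicit. The problem was thus known to be in TOWER and to be P-hard; see [8, Table 1]. Better bounds are known for subclasses, such as coNP for a fixed number of turns [5] and NL for one-counter automata [10].

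The general upper bounds rest on the fact that every long word contains a deeply nested repetition, called a Zimin pattern. Carayol and Göller [9] showed that the length needed is non-elementary even over two letters. That step therefore cannot be improved for arbitrary words.

**Theorem.** There is a polynomial $p$ such that the following hold for arbitrary DPDA, with ε-moves allowed.

1. Two inequivalent DPDA of total size $s$ are distinguished by a word of length at most $2^{2^{2^{p(s)}}}$.
2. Inequivalence is in 2-NEXPTIME. In particular, equivalence is in 2-EXPSPACE.

We do not improve the lower bound.

**Idea of the proof.** We follow the least distinguishing word, maintaining a linear relation between configurations. Three ingredients come from earlier work.

- The operator $\Pi_A$ below is a linear form of the balancing step of [3, 4, 7].
- Our links record equations between configurations, as the exposed equations of [7] do.
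- Lemma 2 is a power series version of Sénizergues' subwords lemma [5], which generalizes Stirling's extension theorem [4].

The new ingredient is control over the stacks that occur. Above a given cut in the stack, the least distinguishing word can continue in only boundedly many ways, whatever lies below (Lemma 4). We use this to organize the stack into *frames*, of which only polynomially many in $L$ have length $L$ (Lemma 7). Each level of a Zimin pattern then costs a polynomial instead of an exponential.

## 2. Automata and series

### Normal form

A machine has states $Q$, stack alphabet $\Gamma$ and input alphabet $\Sigma$, with $|\Sigma|\ge2$. Stacks are written with the top on the left. Each pair $(p,\gamma)\in Q\times\Gamma$ is either

- *silent*, with a single rule $p\gamma\to q$ that pops without reading, or
- *reading*, with exactly one rule $p\gamma\xrightarrow{a}q\alpha$, $|\alpha|\le2$, for each $a\in\Sigma$.

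A word is accepted if it leads to the empty stack in a distinguished state $\top$. The problem is to compare two configurations $c_1,c_2$, each with at most two stack symbols.

The general problem reduces to this one in polynomial time by a standard construction (compare [7] and [8, Proposition 11]), which we recall. Take the disjoint union of the two automata, and add a bottom symbol and an end marker. Record in the state whether an accepting state has been seen since the last letter. Add states $\top,\bot$ that silently pop everything. The end marker leads to $\top$ or $\bot$ according to the recorded flag, and missing moves lead to $\bot$.

Next contract each maximal ε-run from a pair $(p,\gamma)$. It pops $\gamma$, diverges, or stops with a stack of polynomial length. In the last two cases the pair becomes reading, and divergence is treated as having no moves except on the end marker. Finally, shorten right-hand sides by introducing stack symbols for their suffixes.

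Put $n=|Q|$ and $m=\max(|Q|,|\Gamma|,|\Sigma|)$.

### Leading words

Let $S=\mathbb Q\langle\!\langle\Sigma\rangle\!\rangle$ be the ring of power series in noncommuting letters. A series with nonzero constant term is invertible. The derivative $u^{-1}f$ has coefficient $f(uw)$ at $w$.

Order words by length and then lexicographically. This well-order $\prec$ is strictly compatible with concatenation on both sides. Let $\operatorname{lead}f$ be the least word in the support of $f$, and let $\operatorname{ord}f$ be its length. Both are $\infty$ for $f=0$. We have:

- $\operatorname{lead}(f\pm g)\succeq\min(\operatorname{lead}f,\operatorname{lead}g)$, with equality if the two leading words differ;
- $\operatorname{lead}(fg)=\operatorname{lead}f\cdot\operatorname{lead}g$;
- $u\cdot\operatorname{lead}(u^{-1}f)\succeq\operatorname{lead}f$, with equality if $u$ is a prefix of $\operatorname{lead}f$.

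### Sink words

Let $Y_\gamma(p,q)$ be the sum of the words that take $p\gamma$ to the empty stack in state $q$. This defines a matrix $Y_\gamma\in S^{Q\times Q}$. Put $Y_{\gamma_1\cdots\gamma_i}=Y_{\gamma_1}\cdots Y_{\gamma_i}$.

A *tail* is a column $\sigma\in S^Q$. Let $v$ be the unit column at $\top$. Then $(Y_\beta v)_p$ is the characteristic series of the language accepted from $p\beta$.

If $Y_\gamma(p,q)\ne0$, its leading word $s(p,\gamma,q)$ is called a *sink word* of $(p,\gamma)$. Every sink word has length at most
$$K=2^{m^3}.$$
Indeed, derivation trees are binary with at most one letter per node, and a minimal one repeats no triple $(p,\gamma,q)$ along a branch.

By determinism, the supports of the series $Y_\gamma(p,q)$, $q\in Q$, are disjoint, and their union is prefix-free. Hence, for every tail $\sigma$,
$$s(p,\gamma,q)^{-1}(Y_\gamma\sigma)_p=\sigma_q. \tag{1}$$

For a reading pair $A=(p,\gamma)$, define
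$$\Pi_Af=f-\sum_{q:\,Y_\gamma(p,q)\neq0}Y_\gamma(p,q)\cdot\big(s(A,q)^{-1}f\big).$$

**Lemma 1.** We have $\Pi_A(Y_\gamma\sigma)_p=0$ for every $\sigma$. For every $f$ we have $\operatorname{lead}\Pi_Af\succeq\operatorname{lead}f$, with equality if no sink word of $A$ is a prefix of $\operatorname{lead}f$.

*Proof.* The first assertion follows from (1). The summand with sink word $s$ has leading word $s\cdot\operatorname{lead}(s^{-1}f)\succeq\operatorname{lead}f$. For $f\neq 0$, this inequality is strict unless $s$ is a prefix of $\operatorname{lead}f$. ∎

### The subwords lemma

**Lemma 2.** Let $x\in S^{1\times t}$, $N_1,\dots,N_t\in S^{t\times t}$ and $y\in S^t$. For $J\subseteq\{1,\dots,t\}$, let $N_J$ be the product of the $N_j$, $j\in J$, in increasing order. If $\operatorname{ord}(xN_Jy)\ge b$ for every proper subset $J$, then $\operatorname{ord}(xN_1\cdots N_ty)\ge b$.

*Proof.* The order of a row is the least order of its entries. We construct rows $x_0=x,x_1,\dots$ of orders $\delta_0\le\delta_1\le\cdots$ and distinct coordinates $i_0,i_1,\dots$. The row $x_j$ will vanish at $i_0,\dots,i_{j-1}$ and satisfy
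$$\operatorname{ord}\big((x_j-xN_1\cdots N_j)N_Jy\big)\ge b\qquad\text{for all }J\subseteq\{j+1,\dots,t\}. \tag{2}$$
Once $x_j=0$, the conclusion follows from (2). This happens for some $j\le t$.

Suppose $x_j\ne0$, so that $j<t$. Choose a word $u$ of length $\delta_j$ in the support of an entry of $x_j$, and let $i_j$ be that coordinate. Put $r_j=u^{-1}x_j$. This row vanishes at $i_0,\dots,i_{j-1}$ and is invertible at $i_j$.

All entries of $x_j$ have order at least $|u|$, so $r_jy'=u^{-1}(x_jy')$ for every column $y'$. The hypothesis and (2) therefore give
$$\operatorname{ord}(r_jN_Jy)\ge b-\delta_j\qquad\text{for all }J\subseteq\{j+2,\dots,t\}. \tag{3}$$

Put $x_{j+1}=x_jN_{j+1}-\sum_{l\le j}\kappa_lr_l$, choosing $\kappa_0,\dots,\kappa_j\in S$ successively to clear the coordinates $i_0,\dots,i_j$. Each $\kappa_l$ has order at least $\delta_j\ge\delta_l$. Thus $\delta_{j+1}\ge\delta_j$, and (3) for the rows $r_l$ gives (2) for $x_{j+1}$. ∎

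## 3. Relations and moves

Let $W$ be the set of factors of words $ass'$, where $a\in\Sigma$ and each of $s,s'$ is a sink word or empty.

A *head* is a triple $h=(q,u,\beta)\in Q\times W\times\Gamma^*$, with *pending word* $u$ and stack $\beta$. Its value at a tail is
$$h(\sigma)=u^{-1}(Y_\beta\sigma)_q.$$
A head is a *port* if its stack is empty. It is *ready* if $u=\varepsilon$ and its state and top symbol form a reading pair. The number of ports is
$$P=n|W|=2^{O(m^3)}.$$

To *normalize* a head, run the machine on the pending word, including silent moves, until the head is ready or a port. This preserves its value at every tail.

A *relation* is either a *pair* $h-h'$ or a *test* $\Pi_Ah$, with the corresponding value at each tail. The sign of a value will not matter. A normalized relation is *terminal* if it contains a port. A normalized relation that is not terminal has constant term zero at every tail.

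The *descent* of a configuration along a word $w$ is the following procedure. As long as the unread part of $w$ begins with a sink word of the current state and top symbol, read that word and pop the symbol, changing state accordingly. The descent is either *complete*, if it empties the stack, or *stuck* at a reading pair. By (1), its steps compute derivatives of the value.

A *move* applies to a normalized relation that is not terminal. It is guided by a nonempty word $w$. It reads a prefix $z$ of $w$ and produces a new relation.

**Moves on a pair.** Take the descents of both heads along $w$. Let $h$ be the head whose descent reads fewer letters, choosing the first head in a tie. Let $z_0$ be the word it reads, and let $h'$ be the other head.

- **(P1)** Suppose $h$ gets stuck at $A$. Put $z=z_0$. Follow the descent of $h'$ as far as possible within $z$, reaching $q'\beta'$ and leaving a suffix $u$ of $z$ unread. The result is $\Pi_A(q',u,\beta')$.
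- **(P2)** Suppose the descent of $h$ is complete and ends in $q$. Follow the descent of $h'$ until it has first read at least $|z_0|$ letters. Say it has read $z=z_0u$ and reached $q'\beta'$. The result is $(q,u,\varepsilon)-(q',\varepsilon,\beta')$.

In both cases $u$ is empty or a factor of a sink word.

**Moves on a test** $\Pi_A(r,\varepsilon,\beta)$. Write $w=aw'$, and let $A\xrightarrow{a}q_0\alpha$ be the rule for $a$. Let the descent of $q_0\alpha$ along $w'$ read $z_0$, and put $z=az_0\in W$.

- **(T1)** If the descent gets stuck at $A'$, the result is $\Pi_{A'}(r,z,\beta)$.
- **(T2)** If it is complete and ends in $q$, the result is $(r,z,\beta)-(r,s(A,q),\beta)$.

**Lemma 3.** Suppose a move guided by $w$ reads $z$ and changes $f$ into $f'$. Then, for every tail $\sigma$,
$$z\cdot\operatorname{lead}f'(\sigma)\succeq\operatorname{lead}f(\sigma),$$
with equality if $w=\operatorname{lead}f(\sigma)$. The move depends only on $f$ and the first $|z|+K$ letters of $w$. Only (P1) can have $z=\varepsilon$.

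*Proof.* In (P2) and (T2), equation (1) gives $f'(\sigma)=\pm z^{-1}f(\sigma)$.

In (P1) and (T1), let $A'$ be the pair at which the descent gets stuck. By Lemma 1, $\Pi_{A'}$ annihilates the stuck summand of $z^{-1}f(\sigma)$. Hence $f'(\sigma)=\pm\Pi_{A'}(z^{-1}f(\sigma))$. No sink word of $A'$ begins the unread part of $w$, so Lemma 1 gives both the inequality and the case of equality.

The remaining assertions hold because sink words have length at most $K$, and those of reading pairs are nonempty. ∎

The inequality holds even at tails whose leading word is not the guiding word. The next lemma exploits this. Put $E_0=P+P^2+m^2P$.

Consider a finite family of tails $\sigma_e$ and words $w_e$. A *claim* $(z,f)$ consists of a word and a relation. It is *sound* if $z\cdot\operatorname{lead}f(\sigma_e)\succeq w_e$ for all $e$. It is *exact for $e$* if equality holds for that $e$.

**Lemma 4 (few continuations).** Suppose that for each $e$ there is a sound claim $(z_e,f_e)$ that is exact for $e$. Then there is a set $Z$ of at most $E_0$ words such that each $w_e$ has a prefix in $Z$ that extends $z_e$.

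*Proof.* The *kind* of a pair with exactly one port is that port. Every other terminal relation is its own kind. There are at most $E_0$ kinds.

We repeatedly extend the claims and discard indices. Each iteration uses a new kind and stores a sound claim $(z,f)$ of that kind, with $z\prec z_e$ for every remaining index $e$. For a stored claim and a remaining index,
$$z\cdot\operatorname{lead}f(\sigma_e)\succeq w_e=z_e\cdot\operatorname{lead}f_e(\sigma_e)\succ z\cdot\operatorname{lead}f_e(\sigma_e).$$
Therefore
$$\operatorname{lead}f(\sigma_e)\succ\operatorname{lead}f_e(\sigma_e). \tag{4}$$

An iteration first treats each remaining $e$ as follows, normalizing before every step.

- If $f_e$ is not terminal, make the move guided by $\operatorname{lead}f_e(\sigma_e)$, and append the word read to $z_e$. Lemma 3 preserves soundness and exactness.
- If $f_e$ is terminal and has the kind of a stored claim $(z,f)$, then $f_e\ne f$ by (4). So, up to sign, $f=x-h$ and $f_e=x-h'$, with $x$ a port and $h,h'$ ready. Replace $f_e$ by $h-h'$. The claim stays exact by (4), and it stays sound because $z\prec z_e$.

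This procedure stops. Every replacement is followed by a move, and of two consecutive moves at least one reads a letter. Moreover, $z_e$ remains a prefix of $w_e$.

Now every remaining $f_e$ is terminal of an unused kind. Store a claim $(z,f)$ whose word is least among these. Add $z$ to $Z$, and discard all indices with $z_e=z$. After at most $E_0$ iterations no index remains. ∎

## 4. Following the least distinguishing word

We first express the problem as a test. Fix a state $r_0$ and two fresh stack symbols $\gamma_0,\gamma_1$, counted in $\Gamma$ from the outset. Let $a$ be the least letter. The pair $A_0=(r_0,\gamma_1)$ pops to $r_0$ on every letter. The pair $(r_0,\gamma_0)$ goes to $c_1$ on $a$, and to $c_2$ on every other letter. The other new pairs are silent.

If $\chi_i$ is the characteristic series of the language of $c_i$, then
$$\Pi_{A_0}(r_0,\varepsilon,\gamma_0)(v)=\sum_{b\ne a}b\,(\chi_2-\chi_1). \tag{5}$$
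Until the last part of Section 7, assume this series is nonzero. Let $w$ be its leading word.

### Frames

Put $B=5K$. A *seed* is a triple $g=(A,r,\alpha)$, where $A$ is a reading pair, $r\in Q$, $\alpha\in\Gamma^*$ and $1\le|\alpha|\le B$. Let $G$ be the number of seeds.

A *labelled word* is a word whose letters are seeds. When it is used as a stack, the letter $(A,r,\alpha)$ stands for the last symbol of $\alpha$. The *base word* of a seed $g=(A,r,\alpha_1\cdots\alpha_i)$, with $\alpha_1,\dots,\alpha_i\in\Gamma$, is
$$\langle g\rangle=(A,r,\alpha_1)(A,r,\alpha_1\alpha_2)\cdots(A,r,\alpha_1\cdots\alpha_i).$$

A *link* is a tuple $\ell=(x,q,\alpha,\nu)$, consisting of a port, a state, a word in $\Gamma^*$ and a nonempty labelled word. *Frames* are defined inductively.

- Every suffix of a base word is a frame without links.
- Let $\varphi$ be a nonempty frame with no link whose port is $x$. Let $\ell=(x,q,\alpha,\nu)$, and let $\pi$ be a nonempty suffix of $\nu$. Then $(\pi,\ell)\varphi$ is a frame. Its word is $\pi$ followed by the word of $\varphi$.

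In the second case, the *target* of $\ell$ is the head with state $q$, no pending word, and stack $\alpha\,(\nu,\ell)\varphi$.

A nonempty frame thus consists of a nonempty *base piece* under at most $P$ further *pieces*, each carrying a link. The length of a frame is the length of its word. Popping a frame shortens its top piece. **When a piece becomes empty, its link is discarded.** The frames obtained by popping are called the *suffixes* of the frame.

### The search

The search proceeds in *rounds*. A round starts with a seed $g=(A,r,\alpha)$ and nonempty frames $\varphi_d,\dots,\varphi_1$, listed from top to bottom. We say that it *has $d$ frames*. The first round has seed $(A_0,r_0,\gamma_0)$ and no frames.

Put $\varphi_{d+1}=\langle g\rangle$. The round passes through *stages* $j=d+1,d,\dots$. In stage $j$, the current relation is evaluated at
$$\sigma_j=Y_{\varphi_{j-1}\cdots\varphi_1}v.$$

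The stack of each head is kept in the form $\alpha\psi\varphi$. Here $\alpha\in\Gamma^*$ is its *private word*, $\psi$ is its *upper frame* and $\varphi$ is its *lower frame*. Any of them may be empty. Pops remove symbols from the left. All symbols written by a machine rule go into the private word. The steps below maintain the invariant
$$\psi\text{ nonempty}\ \Longrightarrow\ \varphi=\varphi_j. \tag{6}$$

Stage $d+1$ starts with the test $\Pi_A(r,\varepsilon,\varphi_{d+1})$, with $\varphi_{d+1}$ as lower frame. Each *step* normalizes the relation and then performs the first applicable action.

1. **Move.** If the relation is the opening test of the round, or a pair of ready heads, make the move guided by the leading word of its value.

2. **New round.** Suppose the relation is a test $\Pi_{A'}(r',\varepsilon,\alpha\psi\varphi)$ with a ready head. If $\alpha$ is empty, transfer the top stack symbol to $\alpha$, forgetting its label. Start a round with seed $(A',r',\alpha)$ and the nonempty frames among $\psi,\varphi,\varphi_{j-1},\dots,\varphi_1$.

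3. **Jump.** Suppose the relation pairs a port $x$ with a ready head, and $\varphi_j$ has a link with port $x$. Replace $x$ by the target of that link, with the target's frame as lower frame and an empty upper frame.

4. **Exit.** Otherwise the relation is terminal. If $j=1$, stop. If $j>1$, pass to stage $j-1$, changing each stack $\alpha\psi\varphi$ into $\alpha\psi'\varphi_{j-1}$. The new upper frame $\psi'$ is defined as follows.
   - If $\psi$ is empty, put $\psi'=\varphi$.
   - If $\psi$ is nonempty, this head is ready, say in state $q$, and the other head is a port $x$. Let $\nu$ be the word of $\psi$. Create the link $\ell=(x,q,\alpha,\nu)$ and put $\psi'=(\nu,\ell)\varphi$. The links of $\psi$ are forgotten.

In the last case $\psi'$ is a frame, because $\varphi=\varphi_j$ by (6) and no jump was possible.

A *position* in stage $j$ consists of $\varphi_j,\dots,\varphi_1$, the current relation with its stacks decomposed as above, and a flag marking an opening test. The *labelled stacks* of the search are the words $\psi\varphi\varphi_{j-1}\cdots\varphi_1$ of its heads, together with their suffixes.

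**Lemma 5.**

(a) A jump subtracts, up to sign, the relation that was current when its link was created. The frames underneath are the same as they were then.

(b) If the moves so far have read $z$, then $w$ is $z$ followed by the leading word of the current value. The search stops.

(c) Private words have length at most $B$.

(d) If a labelled stack has a suffix $\lambda\beta_1$ with a proper suffix $\lambda\beta_2$, where $\lambda=(A,r,\alpha)$ is a letter, then
$$\operatorname{ord}\Pi_A(r,\varepsilon,\alpha\beta_1)(v)<\operatorname{ord}\Pi_A(r,\varepsilon,\alpha\beta_2)(v).$$

*Proof.* (a) The target reproduces the ready head at the exit that created the link. By (6), nothing underneath a piece changes while its link exists.

(b) Moves preserve the assertion by Lemma 3. Normalizations, exits and new rounds preserve the value. A jump uses a link from an earlier round, and the opening move of every round reads a letter. The subtracted relation therefore has a strictly longer leading word, so the jump preserves the current leading word.

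Every round reads a letter of $w$. Within a round, each jump is followed by a move, and each move on a pair reads a letter or produces a test. A test other than the opening one ends the round or exits. Exits decrease the stage. So the search stops.

(c) Normalizing a head with private word $\alpha$ and pending word $u$ leaves at most $\max(|\alpha|,1)+|u|$ private symbols. Except after (P1), a head with a nonempty pending word has an empty private word. Pending words have length at most $2K+1$, and targets are copied from pairs. Hence heads in pairs have at most $2K+2$ private symbols. After (P1), normalization adds at most $K$ more.

(d) Every labelled stack is a suffix of one obtained by writing a base word on an earlier labelled stack, possibly empty. Letters are therefore written in order from bottom to top, and what lies below a letter never changes.

If $\lambda=(A,r,\alpha)$ lies directly on $\beta$, then $\Pi_A(r,\varepsilon,\alpha\beta)(v)$ is the value at the start of the round that wrote this occurrence of $\lambda$. The letters of a base word are distinct. So the upper of two equal letters was written in a strictly later round, and (b) applies. ∎

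## 5. There are few frames

Each round with exactly $i\ge1$ frames begins an *episode of level $i$*. Its *record* is $(\varphi_i,g)$, where $g$ is the seed of the round. The episode ends with the first step that exits stage $i$ or starts a round with at most $i$ frames.

By (6), the frames $\varphi_i,\dots,\varphi_1$ do not change during the episode. Its *trace* is its sequence of positions, with $\varphi_{i-1},\dots,\varphi_1$ deleted and the stages renumbered accordingly. The last position is the one at which the ending step is taken.

**Episodes are nested.** In stage $j$ of a round with $d$ frames, an episode of each level $i\le\min(j,d)$ is in progress.

To see this, note that the number of frames grows by at most one per round, since upper frames are empty in stage $d+1$. So the latest round with at most $i$ frames has exactly $i$. Its episode has not ended: after an exit from stage $i$, the round stays below stage $i$, and the next round has at most $i$ frames.

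Among these episodes, those of higher level start strictly later and end no later. They therefore have strictly shorter traces. It also follows that every link placed on a frame $\varphi$ was created by the last step of an episode whose record has frame $\varphi$.

**Lemma 6.** The episodes with a given record have at most $E=E_0(m+1)^K$ different traces.

*Proof.* For each episode $e$ with this record, let $\sigma_e$ be the tail under the record's frame. Let $w_e$ be the leading word at the start of $e$.

Consider a position in stage $j$ of such an episode $e$, of level $i$. Append $\varphi_{j-1}\cdots\varphi_i$ to the stacks of its heads. This gives a relation $f$ whose value at $\sigma_e$ is the current value. Let $z$ be the word read since $e$ began. The claim $(z,f)$ is exact for $e$ by Lemma 5(b).

We check by induction that $(z,f)$ is sound for the whole family. At the start, $f$ depends only on the record, so the claim is exact for every member. Moves preserve soundness by Lemma 3. Normalizations, exits and new rounds do not change $f$ as a function of the tail. A jump subtracts a relation $f_0$, and there are two cases.

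- The link was created during $e$. Then $(z_0,f_0)$ is sound for some prefix $z_0$ of $z$, by induction.
- The link belongs to the record's frame. In every member $e'$ of the family, this link was created before $e'$ began. By Lemma 5(a,b), $w_{e'}$ is a suffix of $\operatorname{lead}f_0(\sigma_{e'})$. So $(\varepsilon,f_0)$ is sound.

In both cases $(z,f_0)$ is sound, and subtracting $f_0$ preserves soundness.

Apply Lemma 4 to the last positions of the episodes. Each $w_e$ has a prefix $z\in Z$ that includes everything read during $e$. By Lemma 3, the trace is determined by the record, the word $z$, and the next at most $K$ letters of $w_e$. ∎

Let $\mathcal F$ be the set of nonempty frames that occur in the search, together with their nonempty suffixes. Put
$$F(L)=GB\,(1+GEL)^P.$$

**Lemma 7.** At most $F(L)$ frames in $\mathcal F$ have length at most $L$.

*Proof.* There are at most $GB$ base pieces. Given the frame underneath a further piece, its link is determined by a seed and one of at most $E$ traces. The piece is then determined by its length. There are at most $P$ further pieces. ∎

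**Lemma 8.** Every piece above the base of a frame in $\mathcal F$ is a concatenation of words of frames in $\mathcal F$. All but the topmost of these frames are the record frames of pairwise distinct traces.

*Proof.* Suppose the last step of an episode $e$, of level $i$, creates a link with word $\nu$. We show that $\nu$ has such a decomposition in which all the traces are shorter than that of $e$. This property passes to nonempty suffixes of $\nu$. We use induction on the length of the trace of $e$.

The word $\nu$ is the word of an upper frame $\psi\in\mathcal F$. If $\psi$ has no link, we are done.

Otherwise $\psi=(\pi',\ell')\varphi'$. The link $\ell'$ was created by an episode $e'$ of level $i+1$ with record frame $\varphi'$. It was created during $e$, because when $e$ began the only frame above level $i$ was a base word. So $e'$ has a shorter trace than $e$. By induction, $\pi'$ has a decomposition using traces shorter than that of $e'$. Append $\varphi'$ to it. ∎

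Put $k=K+1$. For $L\ge1$, define
$$D(L)=B+PL\big(1+GE\,F(L)\big),\qquad L^+=kL\,D(L)F(L).$$

**Lemma 9 (repetition).** Every frame in $\mathcal F$ of length at least $L^+$ contains $k$ disjoint occurrences of the word of some frame in $\mathcal F$ of length $L$.

*Proof.* Let $c(\varphi)$ count the occurrences, within the word of $\varphi$, of words of frames in $\mathcal F$ of length $L$. We prove by induction on $|\varphi|$ that
$$|\varphi|\le D(L)\,c(\varphi)\qquad\text{for }\varphi\in\mathcal F\text{ with }|\varphi|\ge L.$$

Decompose each piece above the base by Lemma 8. At most $GE\,F(L)$ traces have a record frame shorter than $L$. So the base piece and all constituents shorter than $L$ have total length at most $D(L)$.

The remaining constituents are shorter than $\varphi$, and the induction hypothesis applies to them. The suffix of $\varphi$ of length $L$ is one more occurrence. It is contained in none of these constituents, since it meets the base piece. This proves the inequality.

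If $|\varphi|\ge L^+$, then $c(\varphi)\ge kL\,F(L)$. By Lemma 7, one word occurs at least $kL$ times. It has length $L$, so $k$ of its occurrences are disjoint. ∎

## 6. Frames are short

Put $\Delta=n(n+1)$ and $R=(n+1)(\Delta+2)$. Define $L_0=1$ and $L_{i+1}=L_i^+$.

**Lemma 10.** Every frame in $\mathcal F$ is shorter than $L_R$.

*Proof.* Suppose not.

*Step 1: a nested repetition.* Apply Lemma 9 repeatedly. We obtain labelled words $Z_R,\dots,Z_0$ such that $Z_R$ is a factor of a labelled stack, each $Z_{i+1}$ contains $k$ disjoint copies of $Z_i$, and $Z_0$ is a single letter $(A,r,\alpha)$.

Put $X_0=Z_0$. Given a factor $X_i$ of $Z_i$, let $X_{i+1}$ be a factor of $Z_{i+1}$ running from the first to the last of $k$ disjoint copies of $X_i$. Then
$$X_{i+1}=X_iM_{i+1},$$
where $M_{i+1}$ is a product of $k-1$ *blocks*, each ending in $X_i$.

For $J\subseteq\{1,\dots,t\}$, the word $X_0M_J$ is a suffix of $X_t$, and it is a proper suffix if $J$ is a proper subset. This follows by induction on $t$, since $X_t=X_{t-1}M_t$ also ends in $X_{t-1}$.

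*Step 2: stabilizing silent moves.* For a word $X$, let $\theta_X$ be the partial map on $Q$ given by popping all of $X$ using only silent rules. Let $I_i$ be the image of $\theta_{X_i}$. Since $X_{i+1}$ ends in $X_i$, we have $I_{i+1}\subseteq I_i$. By the choice of $R$, there is an $i$ with
$$I_i=I_{i+1}=\dots=I_{i+\Delta+1}=:I.$$

For $i<l\le i+\Delta+1$, the map $\theta_{M_l}$ sends $I$ onto $I$, so it permutes $I$. Each block of $M_{i+1}$ also permutes $I$. Indeed, the map of each block has image contained in $I$, and their composite permutes $I$.

Put $\beta=\alpha M_1\cdots M_{i+1}$. As a stack word, it ends in $X_{i+1}$. Suppose a head $(r,u,\beta)$ with $|u|\le K$ normalizes to a port. Since $k>K$, one of the $k$ copies of $X_i$ is popped without reading a letter. The state after that copy lies in $I$, and the remaining blocks keep it in $I$. So the state of the port lies in $I$.

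*Step 3: a linear representation of dimension $\Delta$.* For any tail $\tau$, the series $\Pi_A(r,\varepsilon,\beta)(\tau)$ is a fixed left $S$-linear combination of the values of $(r,\varepsilon,\beta)$ and of at most $n$ heads $(r,s(A,q),\beta)$.

Normalize these heads. The value of a ready head is a fixed left linear combination of the entries $\tau_q$. The value of a port is $u^{-1}\tau_q$, with $q\in I$ by Step 2. Let $U$ be the set of nonempty pending words of these ports, so $|U|\le n$.

Let $\hat\tau$ be the column with entries
$$\tau_q\quad(q\in Q),\qquad u^{-1}\tau_q\quad(q\in I,\ u\in U),$$
padded with zeros to dimension $\Delta$. There is a row $x$ over $S$, independent of $\tau$, such that
$$\Pi_A(r,\varepsilon,\beta)(\tau)=x\hat\tau.$$

Let $T=\{i+2,\dots,i+\Delta+1\}$. For $l\in T$ and $q\in I$ we have $(Y_{M_l}\tau)_q=\tau_{\theta_{M_l}(q)}$, with $\theta_{M_l}(q)\in I$. Hence there are matrices $N_l$ over $S$ such that $\widehat{Y_{M_l}\tau}=N_l\hat\tau$ for all $\tau$.

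*Step 4: the contradiction.* Choose a labelled stack $X_{i+\Delta+1}\,\rho$, and put $y=\widehat{Y_\rho v}$. For $J\subseteq T$,
$$xN_Jy=\Pi_A(r,\varepsilon,\beta M_J\rho)(v).$$
By Step 1 and Lemma 5(d), this series has strictly smaller order for $J=T$ than for every proper subset $J$. Since $|T|=\Delta$, this contradicts Lemma 2. ∎

## 7. Proof of the theorem

### Sizes

The numbers $B,G,E,P,k$ are all at most some $C=2^{2^{O(m^3)}}$. The definitions give $CL^+\le(CL)^{O(P)}$. Since $P=2^{O(m^3)}$ and $R=O(m^3)$,
$$L_R\le 2^{2^{O(m^6)}}.$$

Lemmas 7 and 10 give $|\mathcal F|\le F(L_R)$. The frames of any one round belong to nested episodes, whose traces have different lengths. So a round has at most $GE|\mathcal F|$ frames.

Together with Lemma 5(c), this gives a number
$$H=2^{2^{O(m^6)}}$$
that bounds both $|\mathcal F|$ and the length of every full stack $\alpha\psi\varphi\varphi_{j-1}\cdots\varphi_1$ in the search.

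### Part 1: the distinguishing word

Write each relation with its full stacks, forgetting labels and links. There are $2^{O(H\log m)}$ such relations. By Lemma 5(b), the moves that read a letter start from pairwise different relations. Each move reads $O(KH)$ letters.

When the search stops, its relation is terminal and is evaluated at $v$. At this tail every port has value $0$ or $1$, and $\Pi_A$ fixes constants. The remaining leading word is therefore either empty or a shortest word accepted from a ready head. In the second case its length is at most $KH$.

Thus $|w|\le 2^{2^{2^{O(m^6)}}}$. By (5), deleting the first letter of $w$ gives a word distinguishing $c_1$ from $c_2$. Deleting its end marker gives a word distinguishing the original automata. Since $m$ is polynomial in the input size, Part 1 follows.

### Part 2: the algorithm

We no longer assume that (5) is nonzero. Allow the moves of the search to be guided by arbitrary nonempty words.

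This makes the search a nondeterministic pushdown system. In stage $j$, its stack holds the frames $\varphi_j,\dots,\varphi_1$ above a bottom marker. Its control state holds the current relation and the opening flag. Each step inspects at most two stack entries and replaces them by a bounded number of entries.

The algorithm guesses a list of transitions of this system, with a guiding word for each move. The list has total size $2^{2^{O(m^6)}}$. The algorithm checks each transition by executing it. It accepts if the listed transitions lead from the initial position to a stop with nonzero value.

This takes time polynomial in the size of the list. Reachability in a finite pushdown system is decidable in polynomial time [11]. Whether a terminal relation is nonzero at $v$ is decided by evaluating its ports and testing emptiness of the language of its ready head, if it has one.

*Soundness.* Lemma 5(a) does not depend on the guiding words. If the initial value (5) is zero, moves keep it zero by Lemma 3, and jumps subtract earlier values, which are zero. So the algorithm cannot accept.

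*Completeness.* If (5) is nonzero, list the distinct transitions used by the search of Section 4. Each is described by a bounded number of frames from $\mathcal F$ together with data of size $2^{O(m^3)}$. Their number and sizes are therefore $2^{2^{O(m^6)}}$. By Lemma 3, each guiding word can be truncated to length $O(KH)$. The search stops with nonzero value, so the algorithm accepts this list.

Hence inequivalence is in 2-NEXPTIME, and equivalence is in 2-EXPSPACE. ∎

## References

1. J. Winter, M. M. Bonsangue, J. Rutten. Coalgebraic characterizations of context-free languages. *Logical Methods in Computer Science* 9(3:14), 2013.
2. S. Ginsburg, S. Greibach. Deterministic context free languages. *Information and Control* 9, 1966.
3. G. Sénizergues. L(A)=L(B)? Decidability results from complete formal systems. *Theoretical Computer Science* 251, 2001. Conference version: ICALP 1997.
4. C. Stirling. Deciding DPDA equivalence is primitive recursive. ICALP 2002.
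5. G. Sénizergues. The equivalence problem for t-turn DPDA is co-NP. ICALP 2003.
6. P. Jančar. Equivalences of pushdown systems are hard. FoSSaCS 2014.
7. P. Jančar. A short decidability proof for DPDA language equivalence via first-order grammars. arXiv:1010.4760.
8. P. Jančar, S. Schmitz. Bisimulation equivalence of first-order grammars is ACKERMANN-complete. LICS 2019; arXiv:1901.07170.
9. A. Carayol, S. Göller. On long words avoiding Zimin patterns. arXiv:1902.05540.
10. S. Böhm, S. Göller, P. Jančar. Equivalence of deterministic one-counter automata is NL-complete. STOC 2013.
11. A. Bouajjani, J. Esparza, O. Maler. Reachability analysis of pushdown automata: application to model-checking. CONCUR 1997.
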